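\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Optimal pointwise regularity in the plane]{Optimal Pointwise Schauder Regularity for Convex Fully Nonlinear Elliptic Equations in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of exponents for the interior pointwise $C^{2,\alpha}$ regularity of convex fully nonlinear uniformly elliptic equations in the plane, allowing quadratic growth in the gradient. For every ellipticity ratio $K>1$, this regularity holds if and only if $\alpha<\alpha^*(K)$, where $\alpha^*$ is an explicit function. It equals $0.8823\ldots$ for all $K\geq 4.16$, so it does not degenerate with the ellipticity. The same function is the optimal threshold in the planar Evans--Krylov estimate and in the corresponding Liouville theorem.
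\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the best exponent in the interior pointwise $C^{2,\alpha}$ regularity for viscosity solutions of
\begin{equation}\label{eq}
F(D^2u,Du,u,x)=f\quad\text{in }B_1\subset\R^n,
\end{equation}
mainly for $n=2$. We work under the natural growth condition used by Lian, Wang and Zhang \cite{LWZ}: for $|s|,|t|\le L$,
\begin{equation}\label{SC}
\begin{gathered}
\mathcal M^-(M-N)-\mathcal E\le F(M,p,s,x)-F(N,q,t,x)\le\mathcal M^+(M-N)+\mathcal E,\\
\mathcal E=\mu|p-q|(|p|+|q|)+b_0|p-q|+c_0\,\omega_0(L,|s-t|).
\end{gathered}
\end{equation}
Here $\mathcal M^\pm$ are the Pucci operators with constants $0<\lambda\le\Lambda$, the numbers $\mu,b_0,c_0$ are nonnegative, and $\omega_0(L,\cdot)$ is a modulus of continuity. A typical example is the Bellman equation
\[
\max_{1\le m\le m_0}\big(a_m^{ij}(x)u_{ij}+b_m^i(x)u_i+c_m(x)u\big)+\mu|Du|^2=f .
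\]

Suppose that $F$ is convex in $M$ at the origin and that the data are $C^\alpha$ there. Then $u\in C^{2,\alpha}(0)$ for $\alpha<\bar\alpha$, where $\bar\alpha=\bar\alpha(n,\lambda,\Lambda)$ is the unspecified exponent of Evans \cite{Ev} and Krylov \cite{Kr}. This is due to Caffarelli \cite{Ca} for equations without lower order terms, and to Lian, Wang and Zhang \cite[Theorem 5.1]{LWZ} for \eqref{eq}. For smooth operators every $\alpha<1$ is allowed, also at higher orders \cite[Theorem 2.1]{LZ}. For Lipschitz operators, the question of the true exponent goes back to Br\'ezis and Evans \cite{BE}.

In the plane, Nirenberg \cite{Ni} obtained a $C^{2,\alpha}$ estimate without convexity. Goffi \cite{Go} gave an explicit exponent of order $\lambda/\Lambda$, using the linear theory of Baernstein and Kovalev \cite{BK} (see also \cite{HZ}). Caffarelli, De Silva and Savin \cite{CDS} proved $C^{2,1}$ regularity for the maximum of two constant coefficient operators. Recently, Fern\'andez-Real \cite{FR} found a planar equation with three operators and $\Lambda/\lambda=3$ that has a solution of degree $2+\arctan2/\arctan3$. He also showed that in $\R^4$ the exponent tends to zero as $\Lambda/\lambda\to\infty$. As he points out, the optimal exponent and the possible homogeneities remained unknown even in $\R^2$.

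We determine them. Put $K=\Lambda/\lambda$ and
\begin{equation}\label{alpha}
\alpha_\triangle(K)=\frac{\pi-\arctan\sqrt{3/K}}{\arctan\sqrt{3K}}-1,\qquad
\alpha^*(K)=\min_{1\le K'\le K}\alpha_\triangle(K').
\end{equation}
The function $\alpha_\triangle$ decreases from $1$ to its minimum $0.8823\ldots$, which it reaches at $K_*\approx4.158$, and then increases. Thus $\alpha^*(K)=\alpha_\triangle(\min\{K,K_*\})$. For $n=2$ we prove the following.
\begin{itemize}
\item The pointwise $C^{2,\alpha}$ regularity for \eqref{eq} holds for every $0<\alpha<\alpha^*(K)$, under the remaining hypotheses of \cite[Theorem 5.1]{LWZ} (Theorem \ref{t-main}).
\item For every $K>1$ it fails when $\alpha^*(K)\le\alpha<1$ (Theorem \ref{t-sharp}).
\item For convex equations $G(D^2u)=0$, the Liouville theorem and the interior $C^{2,\alpha}$ estimate hold for $\alpha<\alpha^*(K)$ and for no $\alpha>\alpha^*(K)$ (Theorems \ref{t-liou}, \ref{t-model} and \ref{t-sharp}).
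\end{itemize}
In particular, solutions of every convex uniformly elliptic equation $G(D^2u)=0$ in the plane are $C^{2,0.88}$. We do not determine the exponent for $n\ge3$, where we only obtain the upper bound $\alpha^*(K)$. Nor do we decide whether the $C^{2,\alpha}$ estimate for $G(D^2u)=0$ holds at $\alpha=\alpha^*(K)$.

Let us describe the method. Rescaling reduces the problem to positively homogeneous operators. Such an operator is described by a convex set of coefficient matrices, which we view as a subset of the hyperbolic plane. The Hessian of a solution is a quasiregular map, and the equation becomes linear when the Hessian is taken as the independent variable. Separating variables then gives a periodic eigenvalue problem. A hodograph transformation was used in a similar way by Iwaniec and Manfredi \cite{IM} to find the sharp regularity of $p$-harmonic functions. Our main task is to maximize the eigenvalue over all convex subsets of a hyperbolic disc. We show that the maximum is attained by an equilateral triangle.

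Sections \ref{S2} and \ref{S3} contain definitions and auxiliary facts. The extremal problem is solved in Section \ref{S4}. Section \ref{S5} treats $G(D^2u)=0$, and Section \ref{S6} treats \eqref{eq}. The examples are in Section \ref{S7}.

\begin{notation}
\begin{enumerate}
\item $\mathcal S^n$ is the space of symmetric matrices, $|M|$ is the spectral radius, and $\mathcal P_2$ is the space of polynomials of degree at most $2$.
\item We identify $\R^2$ with $\mathbb C$. Then $v\cdot w=\re(v\bar w)$, and $J$ is multiplication by $i$.
\item $E(v)\in\mathcal S^2$ is the map $z\mapsto\overline{vz}$, and $A_v=I+E(v)$. The eigenvalues of $A_v$ are $1\pm|v|$. Every $M\in\mathcal S^2$ can be written as $E(w)+mI$, and then $\tr(A_vM)=2(m+v\cdot w)$.
\item $k=(K-1)/(K+1)$, $D_k=\{|v|\le k\}$ and $\D=\{|v|<1\}$.
\end{enumerate}
\end{notation}

\section{Notions and terminology}\label{S2}
We write $f\in C^{j,\alpha}(0)$ if $|f(x)-P(x)|\le C|x|^{j+\alpha}$ in $B_1$ for a polynomial $P$ of degree at most $j$. The norm is the least such $C$ plus the size of the coefficients of $P$. Viscosity solutions are understood in the $L^n$ sense \cite{CCKS}, and conditions on $F$ hold for almost every $x$. An inequality $|G(D^2v)|\le B(D^2v,Dv,x)$ means that $v$ is a subsolution of $G+B=0$ and a supersolution of $G-B=0$.

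A \emph{model operator} is a convex function $G$ on $\mathcal S^n$ such that $\mathcal M^-(M-N)\le G(M)-G(N)\le\mathcal M^+(M-N)$. The next definition collects the hypotheses of \cite[Theorem 5.1]{LWZ}.

\begin{definition}
Let $0<\alpha<1$. The pair $(F,f)$ is \emph{$\alpha$-admissible} if $f\in C^{0,\alpha}(0)$, $F$ satisfies \eqref{SC}, and
\begin{gather}
\omega_0(\cdot,rs)\le K_0r^\alpha\omega_0(\cdot,s)\quad(0<r<1,\ s>0),\label{om}\\
|F(M,p,s,x)-G(M,p,s)|\le K_1|x|^\alpha(|M|+1)\,\omega_2(|p|,|s|).\label{osc}
\end{gather}
Here $G$ satisfies \eqref{SC}, is convex in $M$ and vanishes at $(0,0,0)$, and $\omega_2$ is nondecreasing in each variable. A constant is \emph{controlled} if it depends only on $n,\lambda,\Lambda,\alpha,\mu,b_0,c_0,\omega_0,K_0,K_1,\omega_2$, $\|f\|_{C^{0,\alpha}(0)}$ and $\|u\|_{L^\infty(B_1)}$.
\end{definition}

We regard $\D$ as the Klein model of the hyperbolic plane. Geodesics are straight segments, and hyperbolic and Euclidean angles agree at the origin. For $B\in SL_2(\R)$, the matrix $BA_vB^T$ is a positive multiple of some $A_{v'}$. The maps $v\mapsto v'$ are exactly the orientation preserving isometries of $\D$. Lengths and angles of figures in $\D$ are always hyperbolic.

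\section{Preliminary results}\label{P}\label{S3}
The first lemma is the Evans--Krylov theorem \cite[Theorem 6.6]{CC}, and the second is \cite[Theorem 5.1]{LWZ}. In both, $\bar\alpha\in(0,1)$ depends only on $n,\lambda,\Lambda$.

\begin{lemma}\label{l-EK}
If $G$ is a model operator, $G(0)=0$ and $G(D^2u)=0$ in $B_1$, then $\|u\|_{C^{2,\bar\alpha}(\bar B_{1/2})}\le C(n,\lambda,\Lambda)\|u\|_{L^\infty(B_1)}$.
\end{lemma}

\begin{lemma}\label{l-LWZ}
Let $0<\alpha<\bar\alpha$, let $(F,f)$ be $\alpha$-admissible, and let $u$ be a bounded viscosity solution of \eqref{eq}. Then there are $P\in\mathcal P_2$ and a controlled constant $C$ such that, in $B_1$,
\begin{equation}\label{concl}
\begin{gathered}
|u(x)-P(x)|\le C|x|^{2+\alpha},\qquad |DP(0)|+|D^2P|\le C,\\
|F(D^2P,DP(x),P(x),x)-f(0)|\le C|x|^\alpha .
\end{gathered}
\end{equation}
\end{lemma}

We use the following elementary hyperbolic geometry (see \cite[Chapter 7]{Be}).
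\begin{enumerate}
\item[(H1)] In a triangle with angles $a_1,a_2,a_3$, the side $\ell$ opposite to $a_1$ satisfies $\cosh\ell=(\cos a_1+\cos a_2\cos a_3)/(\sin a_2\sin a_3)$.
\item[(H2)] Let a segment of length $\ell>0$ and an ideal point form a triangle, possibly degenerate, with angles $b,b'\in[0,\pi]$ at the ends of the segment. Then either $\{b,b'\}=\{0,\pi\}$, or $b,b'\in(0,\pi)$ and $\tan(b/2)\tan(b'/2)=e^{-\ell}$.
\item[(H3)] The boundary of a compact convex set has total turning at least $2\pi$.
\item[(H4)] An arc of $\partial D_k$ with central angle $\phi$ has total turning $\phi/\sqrt{1-k^2}$. A chord that meets $\partial D_k$ at the angle $\vartheta\le\pi/2$ has central angle at most $2\vartheta$, and its length satisfies $\tanh(\ell/2)=k\sin\vartheta$.
\item[(H5)] An equilateral triangle with angles $2t$ inscribed in $\partial D_k$ satisfies $k^2=1-3\tan^2t$ and $\cosh(\ell/2)=1/(2\sin t)$.
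\end{enumerate}

The last lemma describes the function in \eqref{alpha}. Put $\sigma_\triangle(k)=1+2/\alpha_\triangle(K)$.

\begin{lemma}\label{l-fun}
Define $t\in(0,\pi/6]$ by $k^2=1-3\tan^2t$, and put $b=\arcsin(2\sin t)$ and $\psi=\arctan\sqrt{3K}$. Then
\begin{equation}\label{sig}
\alpha_\triangle(K)\,\psi=\frac\pi2-t,\qquad \sigma_\triangle(k)=\frac{3\pi-2b}{\pi-2t}.
\end{equation}
Moreover, $\sigma_\triangle(0)=\sigma_\triangle(1^-)=3$, and there is $k_*\in(0,2/3)$ such that $\sigma_\triangle$ increases strictly on $[0,k_*]$ and decreases strictly on $[k_*,1)$.
\end{lemma}
\begin{proof}
Let $\psi'=\arctan\sqrt{3/K}$. Since $2\sqrt K/(1+K)=\sqrt{1-k^2}=\sqrt3\tan t$, we have $\tan(\psi+\psi')=-\cot t$. Hence $\psi+\psi'=\pi/2+t$. Also $\sin(\psi-\psi')=k\sin(\psi+\psi')=k\cos t=\cos b$, so $\psi-\psi'=\pi/2-b$. This gives \eqref{sig} and the two limiting values.

The derivative $db/dt=2/k$ increases strictly with $t$, and $(\pi-2t)\,d\sigma_\triangle/dt=2(\sigma_\triangle-2/k)$. The function $(\pi-2t)(\sigma_\triangle-2/k)$ has derivative $-(\pi-2t)\,d^2b/dt^2<0$, and it runs from $\pi$ to $-\infty$. So $\sigma_\triangle$ has exactly one critical point $k_*$, a maximum, and $2/k_*=\sigma_\triangle(k_*)>3$.
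\end{proof}

\section{The extremal problem}\label{S4}
Let $\A\subset\D$ be a nonempty compact convex set with support function $h(s)=\max_{v\in\A}v\cdot e^{is}$. For almost every $s$ the maximum is attained only at $v(s)=(h+ih')e^{is}$. Define
\[
\Gamma(s)=\frac{E(e^{is})-h(s)I}{\sqrt{1-h(s)^2}},\qquad S(s)=\frac{I-E(v(s))}{1-h(s)^2}.
\]
Then $\det\Gamma=-1$ and $S$ is uniformly positive definite. With $E=E(e^{is})$ we have $E^2=I$, $EE'=J$ and $JE'=E$, and these give $\Gamma^{-1}\Gamma'=JS$. For $\beta>0$ consider nonzero solutions of
\begin{equation}\label{ode}
\Gamma\xi'=\beta\Gamma'\xi,\qquad\text{that is,}\qquad \xi'=\beta JS\xi .
\end{equation}
The angle $\theta=\arg\xi$ satisfies
\begin{equation}\label{theta}
\theta'=\beta\,\frac{1-\re(v(s)e^{2i\theta})}{1-h^2}>0 .
\end{equation}
By a \emph{period} we mean any interval of length $2\pi$.

\begin{theorem}\label{t-ext}
Let $\A\subset D_k$. If a nonzero solution of \eqref{ode} turns by at most $2\pi$ over a period, then $1/\beta\ge\alpha^*(K)$.
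\end{theorem}

\begin{remark}\label{r-inv}
The problem is invariant under isometries. For $B\in SL_2(\R)$, the pair $(B^{-T}\Gamma B^{-1},B\xi)$ solves \eqref{ode} for the image of $\A$, after an increasing bi-Lipschitz change of $s$ that preserves periods. The quantity $\xi\cdot\Gamma\xi$ is unchanged. So is the property of turning by less than, exactly, or more than $2\pi$ over a period. The ideal point $z=e^{-2i\theta}$ moves with the isometry, because $A_z=2\xi\xi^T/|\xi|^2$.
\end{remark}

Put $\sigma=2\beta+1$, and let $\Sigma(k)$ be the supremum of $\sigma$ under the hypotheses of the theorem. We must show that $\Sigma(k)\le\sigma_\triangle(\min\{k,k_*\})$, so we may assume $\Sigma(k)>3$.

By \eqref{theta}, $\beta$ is bounded. Uniform convergence of support functions implies bounded almost everywhere convergence of their derivatives. Hence, by Blaschke's selection theorem, the supremum is attained and the maximizers form a compact set. Fix a maximizer $(\A,\xi,\beta)$ for which $\kappa=\max_\A|v|$ is least. Since $\beta$ cannot be increased, we have:
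\begin{equation}\label{min}
\begin{gathered}
\text{for every convex subset of $D_k$, every nonzero solution of \eqref{ode} turns}\\
\text{by at least $2\pi$ over a period, and $\xi$ turns by exactly $2\pi$.}
\end{gathered}
\end{equation}
The set $\A$ is not a point, because $\A=\{0\}$ gives $\theta'=\beta$ and $\sigma=3$. Moreover,
\begin{equation}\label{centre}
0\in\conv(\A\cap\partial D_\kappa).
\end{equation}
Otherwise $\A\cap\partial D_\kappa$ lies in an open half circle, and a small isometry moves $\A$ into the interior of $D_\kappa$. We study this maximizer in four lemmas.

\begin{lemma}\label{l-var}
The solution $\xi$ is $2\pi$-periodic. If $\Pi=(1-h^2)^{-3/2}\,\xi\cdot\Gamma\xi$, then
\begin{equation}\label{var}
\int_0^{2\pi}\Pi\,(h_1-h)\,ds\le0
\end{equation}
for the support function $h_1$ of every compact convex subset of $D_k$. The same holds after any isometry, with $D_k$ replaced by its image.
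\end{lemma}
\begin{proof}
Let $[s_0,s_1]$ be a period over which $\xi$ turns by $2\pi$. The solution operator of \eqref{ode} has determinant one, so $\partial\theta(s_1)/\partial\theta(s_0)=|\xi(s_0)|^2/|\xi(s_1)|^2$. By \eqref{min} this derivative equals $1$. Hence $\xi$ is periodic.

For $0\le\varepsilon\le1$, the function $(1-\varepsilon)h+\varepsilon h_1$ is the support function of a subset of $D_k$. Keep $\xi(s_0)$ fixed, and denote the $\varepsilon$-derivative at $0$ by a dot. Then $\det(\xi,\dot\xi)'=\beta\,\xi\cdot\dot S\xi$. From $\Gamma J\Gamma=-J$ we see that $S=\Gamma J\Gamma'$ and that $\Gamma J\dot\Gamma=-\dot\Gamma J\Gamma$ is symmetric. Together with \eqref{ode}, this gives
\[
\xi\cdot\dot S\xi=(\xi\cdot\Gamma J\dot\Gamma\xi)'+2(1+\beta)\,\xi\cdot\dot\Gamma J\Gamma'\xi .
\]
Let $c=(1-h^2)^{-1/2}$ and $Z=c^3(hE-I)$. Then $\dot\Gamma=\dot hZ$ and $\Gamma'=cE'+h'Z$. The matrix $ZJZ$ is antisymmetric, and $cZJE'=-c^3\Gamma$. Hence $\xi\cdot\dot\Gamma J\Gamma'\xi=-\dot h\,\Pi$, and by \eqref{min},
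\[
0\le|\xi(s_1)|^2\,\dot\theta(s_1)=-2\beta(1+\beta)\int_0^{2\pi}\Pi\,(h_1-h)\,ds .
\]
The image of $D_k$ under an isometry is convex, so the last assertion follows from Remark \ref{r-inv} by the same argument.
\end{proof}

Put $\varphi=2\theta+s$. Then $\Pi$ has the sign of $\cos\varphi-h=z\cdot e^{is}-h$. Since $h^2+h'^2<1$, the functions $s\pm\arccos h$ are strictly increasing. Hence the functions $\varphi\pm\arccos h$ are strictly increasing too, and they gain $6\pi$ over a period. It follows that $\{\Pi>0\}$ is the union of the intervals
\[
I_j=(s_j^-,s_j^+)=\{s:\ |\varphi-2\pi j|<\arccos h\},
\]
three in each period, and that $\Pi<0$ in the interior of $N_j=[s_j^+,s_{j+1}^-]$.

\begin{lemma}\label{l-str}
The boundary of $\A$ consists of three pieces $C_1,C_2,C_3$, joined in cyclic order by three segments, which may have zero length. Each $C_j$ is a point or an arc of $\partial D_\kappa$. Support lines with normal angle in $I_j$ touch $\A$ in $C_j$. If $C_j$ is an arc, its normal angles lie in $\bar I_j$. The segment from $C_j$ to $C_{j+1}$ has its normal angle in $N_j$.
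\end{lemma}
\begin{proof}
We first show that $|I_j|<\pi$. Let $\varphi_0(s)=2\theta(s_j^-)+s$. For $s\in(s_j^-,s_j^+]$, monotonicity gives
\[
\varphi_0+\arccos h>2\pi j\ge\varphi-\arccos h>\varphi_0-\arccos h .
\]
Hence $z(s_j^-)\cdot e^{is}=\cos\varphi_0>h(s)$. Let $v\in\A$ lie on the support line with normal angle $s_j^-$. The sinusoid $(z(s_j^-)-v)\cdot e^{is}$ vanishes at $s_j^-$ and is positive on $(s_j^-,s_j^+]$. So $|I_j|<\pi$.

The support lines with normal angles $s_j^\pm$ therefore meet at a point $V_j\in\R^2$. Let $W_j^\pm$ be the points of $\A$ on these lines nearest to $V_j$, and let $T_j=\conv\{W_j^-,V_j,W_j^+\}$. For $s\in I_j$, the support line touches $\A$ in $T_j$. If $s\notin I_j$ modulo $2\pi$, write $e^{is}=pe^{is_j^-}+qe^{is_j^+}$, where $p\le0$ or $q\le0$. If, say, $p\le0$, then
\[
V_j\cdot e^{is}=p\,h(s_j^-)+q\,h(s_j^+)\le W_j^+\cdot e^{is}\le h(s).
\]
Thus the support function $h_1$ of $\conv\bigcup_j(T_j\cap D_\kappa)$ satisfies $h_1\ge h$ on every $I_j$ and $h_1\le h$ on every $N_j$. By \eqref{var}, $h_1=h$. In particular $T_j\cap D_\kappa\subset\A$.

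If $V_j\in D_\kappa$, then $W_j^\pm=V_j$, and we put $C_j=\{V_j\}$. Otherwise the segments $(W_j^\pm,V_j]$ do not meet $D_\kappa$. Then $W_j^\pm\in\partial D_\kappa$ and $T_j\cap D_\kappa$ is a circular segment, whose arc we call $C_j$. Since $\A=\conv\bigcup_jC_j$, the lemma follows.
\end{proof}

Now let a point $v\in\partial\A$ and a support line through it, with normal angle $s$, travel counterclockwise around $\A$. Define the \emph{phase} $\chi$ as the angle at $v$ from the ray pointing to $z(s)$ to the outer normal. For fixed $(v,s)$ it is an increasing function of $\varphi$. We choose the branch that sends $2\pi j\pm\arccos h$ to $2\pi j\pm\pi/2$. Then $\chi$ is continuous and gains $6\pi$ in one circuit. Moreover, $|\chi-2\pi j|<\pi/2$ on $I_j$, and $\chi-2\pi j\in[\pi/2,3\pi/2]$ on $N_j$. The phase changes as follows.
\begin{enumerate}
\item[(a)] At a corner, $\chi$ increases by $\sigma$ times the exterior angle. Indeed, move the corner to the origin. On its normal cone we then have $h=0$, $S=I$ and $\chi=\varphi$. So $\chi'=\sigma$, $|\xi|$ is constant, and $\Pi=|\xi|^2\cos\chi$.
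\item[(b)] Along an arc $C_j$ of total turning $\tau$, the phase increases by at least $\sigma\tau$. Indeed, $\cos\chi=(\cos\varphi-\kappa)/(1-\kappa\cos\varphi)\ge0$ there, and \eqref{theta} gives $\chi'=(\sigma+\kappa\cos\chi)/\sqrt{1-\kappa^2}$.
\item[(c)] Along the segment from $C_j$ to $C_{j+1}$, if it has positive length, $z$ is fixed and lies on the closed inner side. Let $b$ and $b'$ be the angles in (H2) at its initial and final points. Then $\chi-2\pi j$ runs from $3\pi/2-b$ to $\pi/2+b'$. In particular, $\chi$ drops by less than $\pi$.
\end{enumerate}

\begin{lemma}\label{l-tri}
The set $\A$ is a nondegenerate triangle with vertices $C_1,C_2,C_3$.
\end{lemma}
\begin{proof}
Suppose that $C_1$ is an arc of total turning $\tau>0$, and let $V$ be its final point. Since $N_1$ has positive length, $\partial\A$ leaves $V$ along a segment. By \eqref{centre}, the exterior angle $\vartheta$ at $V$ lies in $(0,\pi/2]$.

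This segment is the one from $C_1$ to $C_2$. Otherwise $C_2=\{V\}$, and the normal cone at $V$ contains $N_1\cup I_2$. Then $\sigma\vartheta\ge2\pi$, so $\sigma\ge4$. But in that case at most two segments have positive length, and (a)--(c) with (H3) give $6\pi>2\pi\sigma-2\pi$, that is, $\sigma<4$.

Thus, at $V$, the quantity $\chi-2\pi$ runs from some $\chi_0\in[-\pi/2,\pi/2]$ to $\chi_0+\sigma\vartheta=3\pi/2-b$. Move $V$ to the origin, so that its normal cone is $[0,\vartheta]$. Sliding $V$ along the circle lengthens or shortens $C_1$. It changes $h$ by $\pm\varepsilon\sin s\,\mathbf 1_{[0,\vartheta]}+o(\varepsilon)$ in $L^1$. By \eqref{var} and (a), $\int_0^\vartheta\cos(\chi_0+\sigma s)\sin s\,ds=0$. With $Y=\sigma\vartheta/3\le2\pi/3$, this reads
\[
\int_0^Y\cos(\chi_0+3y)\sin(3y/\sigma)\,dy=0 .
\]
The first factor is first nonnegative and then nonpositive. The ratio $\sin y/\sin(3y/\sigma)$ decreases on $(0,Y]$, because $\sigma>3$ and $y\cot y$ decreases on $(0,\pi)$. Hence
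\[
0\le\int_0^Y\cos(\chi_0+3y)\sin y\,dy=\tfrac12\cos(\chi_0+2Y)\sin^2Y .
\]
Since $-\pi/2<\chi_0+2Y<3\pi/2$, we obtain $\chi_0+2Y\le\pi/2$. Then $Y\le\pi/2$ and $b\ge\pi-Y\ge\pi/2$. The symmetric argument applies at the initial point of $C_1$, with exterior angle $\vartheta'$ and with $\chi-2\pi=\chi_0'$ at the start of the arc. So
\begin{equation}\label{arc}
\chi_0+\tfrac23\sigma\vartheta\le\tfrac\pi2,\qquad-\chi_0'+\tfrac23\sigma\vartheta'\le\tfrac\pi2,
\end{equation}
and the angle in (H2) is at least $\pi/2$ at both ends of any arc.

By (H2), no segment can then join two arcs. So $C_2$ and $C_3$ are points, namely the far ends of the two segments adjacent to $C_1$. Add the inequalities \eqref{arc}, and use $\chi_0-\chi_0'\ge\sigma\tau$ and $\sigma>3$. We get $\tau+2\vartheta+2\vartheta'<\pi$. Prolong the two segments to chords of $\partial D_\kappa$. By (H4), these chords and $C_1$ together subtend a central angle less than $\pi$. Hence $\A$ lies in the convex hull of an arc shorter than a half circle, which contradicts \eqref{centre}.

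Thus all $C_j$ are points. If $\A$ were a segment, one of its ends would coincide with exactly one $C_j$. The normal cone there would lie in $N_{j-1}\cup I_j\cup N_j$, and (a) would give $\sigma\pi\le3\pi$, a contradiction.
\end{proof}

Write $C_i=\{V_i\}$, and let $a_i$ be the interior angle at $V_i$. Let $\ell_{ij}$ be the length of $V_iV_j$, and let $b_{ij}$ be the angle in (c) of this side at $V_i$. By (a) and (c), for $\{i,j,m\}=\{1,2,3\}$,
\begin{equation}\label{vertex}
\sigma(\pi-a_i)+b_{ij}+b_{im}=3\pi .
\end{equation}
If $V_i\in\partial D_k$, let $\vartheta_{ij}$ be the angle between $V_iV_j$ and $\partial D_k$ at $V_i$, so that $\vartheta_{ij}+\vartheta_{im}=\pi-a_i$. Finally, put
\[
\Theta(a)=\sigma(\pi-a)+2\arctan\big(\sigma\tan(a/2)\big).
\]
Since $\Theta'=-\sigma+\sigma/(\cos^2\frac a2+\sigma^2\sin^2\frac a2)$, this function decreases strictly on $(0,\pi)$.

\begin{lemma}\label{l-force}
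If $|V_i|<k$, then $\Theta(a_i)=3\pi$ and $b_{ij}=b_{im}$. If $|V_i|=k$, then $\Theta(a_i)\le3\pi$, and $\vartheta_{ij}\ge\vartheta_{im}$ implies $b_{ij}\le b_{im}$.
\end{lemma}
\begin{proof}
Move $V_i$ to the origin, so that its normal cone is $[-y,y]$ with $y=(\pi-a_i)/2$. Let $b_\pm$ be the angles at $V_i$ that belong to the sides with normal angles $\pm y$. Put $\delta=(b_--b_+)/2$ and $\bar b=(b_++b_-)/2=3\pi/2-\sigma y$. On the cone, $\chi=\sigma s+\delta$ modulo $2\pi$. Moving the vertex by $\varepsilon e$ changes $\int\Pi h$ by $\varepsilon|\xi|^2\,e\cdot\mathcal F+o(\varepsilon)$, where
\begin{gather*}
\mathcal F=\int_{-y}^y\cos(\sigma s+\delta)e^{is}\,ds=\frac{2}{\sigma^2-1}\,(U_1\cos\delta-iU_2\sin\delta),\\
U_1=\sin\bar b\sin y-\sigma\cos\bar b\cos y,\qquad U_2=\sigma\sin\bar b\sin y-\cos\bar b\cos y .
\end{gather*}
By \eqref{var}, $\mathcal F=0$ if the vertex is interior to the disc. Otherwise $\mathcal F$ is a nonnegative multiple of the outer normal $e^{is_0}$ of the disc, where $|s_0|\le y<\pi/2$.

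If $|\delta|=\pi/2$, then $\bar b=\pi/2$ and $\mathcal F$ is nonzero and purely imaginary, which is impossible. So $|\delta|<\pi/2$ and $U_1\ge0$, with equality at an interior vertex. Now $U_1\ge0$ means $\bar b\ge\arctan(\sigma\cot y)$. By \eqref{vertex} this is $\Theta(a_i)\le3\pi$, and the cases of equality correspond. It also implies $U_2>0$. Hence $\delta=0$ at an interior vertex. At a boundary vertex, the two sides meet the circle at the angles $\vartheta_\pm=y\mp s_0$. If $\vartheta_+\ge\vartheta_-$, then $\im\mathcal F\le0$, so $\delta\ge0$ and $b_+\le b_-$. The other case is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ext}]
\emph{Step 1. If $\A$ is equilateral, then $\sigma=\sigma_\triangle(\kappa)$.}
By \eqref{centre}, $\A$ is inscribed in $\partial D_\kappa$. Let $2t$ be its angle and $\ell$ its side. By Lemma \ref{l-force} and \eqref{vertex}, all $b_{ij}$ have the same value $b$. By (H2) and (H5), $b<\pi/2$ and $\sin b=1/\cosh(\ell/2)=2\sin t$. Now compare \eqref{vertex} with \eqref{sig}.

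\emph{Step 2. If $\kappa<k$, then $\A$ is equilateral. If $\kappa=k$, then $\A$ is inscribed in $\partial D_k$.}
In the first case $\Theta(a_i)=3\pi$ for all $i$. In the second case, suppose that $|V_1|<k$. By \eqref{centre}, $V_2V_3$ is a diameter. In the triangle $0V_1V_2$, the side $0V_1$ is shorter than $0V_2$. So the angle at $V_1$ exceeds the angle at $V_2$, and therefore $a_1>a_2$. This gives $\Theta(a_2)>\Theta(a_1)=3\pi$, contrary to Lemma \ref{l-force}.

\emph{Step 3. If $\kappa=k\le k_*$, then $\A$ is equilateral.}
Here $\vartheta_{ij}=\vartheta_{ji}\le\pi/2$. Label the vertices so that $\vartheta_{12}\ge\vartheta_{13}\ge\vartheta_{23}$, and put $\Delta=\vartheta_{12}-\vartheta_{23}$. Lemma \ref{l-force} gives $b_{12}\le b_{13}$, $b_{21}\le b_{23}$ and $b_{31}\le b_{32}$. Using \eqref{vertex} at $V_1$ and $V_3$, we get
\begin{equation}\label{slope}
b_{32}-b_{12}\ge\sigma\Delta/2,\qquad b_{23}-b_{21}\ge0 .
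\end{equation}
If one of these four angles is $0$ or $\pi$, then (H2) and \eqref{slope} force $b_{12}=b_{32}$, so $\Delta=0$. Otherwise $\ell_{ij}=L(b_{ij})+L(b_{ji})$, where $L(b)=-\log\tan(b/2)$ satisfies $L'\le-1$. Then \eqref{slope} gives $\ell_{12}-\ell_{23}\ge3\Delta/2$. On the other hand, (H4) and $k<2/3$ give
\[
\frac{d\ell}{d\vartheta}=\frac{2k\cos\vartheta}{1-k^2\sin^2\vartheta}\le2k<\frac43 .
\]
Hence $\ell_{12}-\ell_{23}\le4\Delta/3$, and again $\Delta=0$.

\emph{Step 4.} For $k\le k_*$, the previous steps and Lemma \ref{l-fun} give $\Sigma(k)=\sigma_\triangle(\kappa)\le\sigma_\triangle(k)$. It remains to show that $\Sigma\le\sigma_*:=\sigma_\triangle(k_*)$ everywhere. If not, then $\Sigma(k)>\sigma_*$ for all $k$ close to $1$, because $\Sigma$ is nondecreasing. By Steps 1 and 2, the corresponding triangles are inscribed in $\partial D_k$. They contain $0$, so their diameters tend to infinity as $k\to1$. But by \eqref{vertex} all their angles are at least $\pi-3\pi/\sigma_*>0$, so their sides are bounded by (H1). This contradiction completes the proof.
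\end{proof}

\section{Regularity for the model equation}\label{S5}
In this section $n=2$ and $0<\alpha<\alpha^*(K)$.

\begin{theorem}\label{t-liou}
Let $G$ be a model operator, and let $u$ be a viscosity solution of $G(D^2u)=0$ in $\R^2$ with $|u(x)|\le C(1+|x|)^{2+\alpha}$. Then $u\in\mathcal P_2$.
\end{theorem}

\begin{theorem}\label{t-model}
Let $G$ be a model operator with $G(0)=0$, and let $u$ be a viscosity solution of $G(D^2u)=0$ in $B_1$. Then
\[
\|u\|_{C^{2,\alpha}(\bar B_{1/2})}\le C\|u\|_{L^\infty(B_1)},
\]
where $C$ depends only on $K$ and $\alpha$.
\end{theorem}

\begin{remark}
The passage from a Liouville theorem to an estimate is a standard blow-up argument; see \cite{Sim,Hu}. Note that $\alpha^*(3)=\arctan2/\arctan3$. So the planar example in \cite{FR} has the lowest possible regularity for its ellipticity ratio.
\end{remark}

The key step is the homogeneous case.

\begin{lemma}\label{l-cone}
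Let $G$ be a positively homogeneous model operator. If $u\in C^2(\R^2)$ solves $G(D^2u)=0$ and $|D^2u(x)|\le C(1+|x|)^\alpha$, then $u\in\mathcal P_2$.
\end{lemma}
\begin{proof}
We have $G(M)=\max\tr(AM)$, where $A$ ranges over a compact convex set of matrices with $\lambda I\le A\le\Lambda I$. Each such $A$ is a positive multiple of some $A_v$, and these points $v$ form a compact convex set $\A\subset D_k$. Thus $G(E(w)+mI)=0$ if and only if $m=-\max_{v\in\A}v\cdot w$. The nonzero zeros of $G$ are therefore the matrices $e^t\Gamma(s)$.

Use the complex coordinate $z=x_1+ix_2$, and write $D^2u=E(w)+mI$. Then $w=2u_{zz}$ and $m=2u_{z\bar z}$, and $m$ is a $k$-Lipschitz function of $w$. So a difference $U=u(\cdot+e)-u$ satisfies $|U_{z\bar z}|\le k|U_{zz}|$. For a cutoff function $\eta$, the identity $\|(\eta U_z)_z\|_2=\|(\eta U_z)_{\bar z}\|_2$ gives $(1-k)\|\eta U_{zz}\|_2\le C\|U_zD\eta\|_2\le C|e|$. Hence $w\in W^{1,2}_{\rm loc}$, and
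\[
|w_{\bar z}|=|m_z|=\tfrac12|Dm|\le\tfrac k2\,(|w_z|+|w_{\bar z}|).
\]
Thus $w$ is quasiregular.

Suppose that $u\notin\mathcal P_2$, so that $w$ is not constant. By Sto\"ilow's factorization, $w=\Phi\circ g$, where $\Phi$ is entire and $g$ is a quasiconformal homeomorphism of $\mathbb C$. Both $g$ and $g^{-1}$ grow at most polynomially (see \cite[Chapters 3 and 5]{AIM} for these facts). Hence $\Phi$ is a polynomial, of some degree $d\ge1$. Near infinity it is the $d$-th power of a conformal map.

Inverting, we obtain a sense preserving quasiconformal homeomorphism $X$ from a half cylinder $(t_0,\infty)\times(\R/2\pi d\mathbb Z)$ onto a punctured neighborhood of infinity, such that
\[
D^2u(X(t,s))=e^t\Gamma(s),\qquad |X(t,s)|\le Ce^{Nt}
\]
for some $N$. Here we used that $(t,s)\mapsto\log w=t+is-\frac12\log(1-h(s)^2)$ is bi-Lipschitz. For large $t$, the curve $X(t,\cdot)$ winds once around the origin.

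The map $Du\circ X\in W^{1,2}_{\rm loc}$ has differential $e^t\Gamma\,dX$. Its mixed second derivatives agree as distributions, so $\Gamma X_s=\Gamma'X_t$ almost everywhere. That is,
\[
X_t=\mathcal DX,\qquad \mathcal D=-S^{-1}J\partial_s .
\]
With domain $H^1(\R/2\pi d\mathbb Z;\R^2)$, the operator $\mathcal D$ is self-adjoint for the scalar product $\int\xi\cdot S\tilde\xi\,ds$ and has compact resolvent. Its eigenvalue equation is \eqref{ode}. Therefore
\[
X(t,\cdot)=\sum_jc_je^{\beta_jt}\xi_j
\]
in an orthonormal basis of eigenfunctions, and $c_j=0$ whenever $\beta_j>N$.

Let $\beta$ be the largest eigenvalue that occurs, and let $\xi\neq0$ be the corresponding component. Then $e^{-\beta t}X(t,\cdot)\to\xi$ in the graph norm of $\mathcal D$, hence uniformly. As a solution of a linear system, $\xi$ never vanishes. The growth assumption gives $e^t\le C|X|^\alpha\le Ce^{\alpha\beta t}$ for large $t$, so $\beta\ge1/\alpha$. Finally, $\xi$ winds once around the origin over $[0,2\pi d]$. By \eqref{theta}, it turns by at most $2\pi$ over $[0,2\pi]$. Theorem \ref{t-ext} gives $\alpha\ge1/\beta\ge\alpha^*(K)$, a contradiction.
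\end{proof}

\begin{proof}[Proof of Theorem \ref{t-liou}]
By Lemma \ref{l-EK}, $u\in C^2$. Subtract its Taylor polynomial at $0$ and translate $G$ accordingly. Then $G(0)=0$, and $u$, $Du$, $D^2u$ vanish at $0$. Put $H(R)=\sup_{B_R}|D^2u|$. Lemma \ref{l-EK} gives $H(R)\le CR^\alpha$ for $R\ge1$, and $H(r)\le C(r/R)^{\bar\alpha}H(R)$ for $r\le R/2$. So if $u\not\equiv0$, then $H(R)\to\infty$.

Fix $\alpha'\in(\alpha,\alpha^*(K))$. Let $R_m$ maximize $R^{-\alpha'}H(R)$ on $[m,\infty)$, and put $H_m=H(R_m)$ and $u_m(x)=u(R_mx)/(R_m^2H_m)$. Then
\[
D^2u_m(0)=0,\qquad\sup_{B_1}|D^2u_m|=1,\qquad\sup_{B_R}|D^2u_m|\le R^{\alpha'}\quad(R\ge1).
\]
The function $u_m$ solves the equation with operator $G(H_m\,\cdot)/H_m$. By convexity, these operators converge locally uniformly to a positively homogeneous model operator. By Lemma \ref{l-EK}, a subsequence of $u_m$ converges in $C^2_{\rm loc}$. The limit has a nonconstant Hessian, contrary to Lemma \ref{l-cone}.
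\end{proof}

\begin{proof}[Proof of Theorem \ref{t-model}]
We may assume $\lambda=1$. By Lemma \ref{l-EK}, translation and scaling, it suffices to prove the following. If $u$, $Du$, $D^2u$ vanish at $0$ and $H(1)\le1$, then $H(r)\le Cr^\alpha$.

If this fails, there are $G_m$, $u_m$ and $\rho_m$ with $\rho_m^{-\alpha}H_m(\rho_m)\ge m$, where now $H_m(r)=\sup_{B_r}|D^2u_m|$. Let $r_m$ maximize $r^{-\alpha}H_m(r)$ on $[\rho_m,1]$. Then $r_m\to0$. The functions $\tilde u_m(x)=u_m(r_mx)/(r_m^2H_m(r_m))$ solve model equations and satisfy
\[
D^2\tilde u_m(0)=0,\qquad\sup_{B_1}|D^2\tilde u_m|=1,\qquad\sup_{B_R}|D^2\tilde u_m|\le R^\alpha\quad(1\le R\le1/r_m).
\]
Along a subsequence, the operators converge locally uniformly and $\tilde u_m$ converges in $C^2_{\rm loc}(\R^2)$. The limit contradicts Theorem \ref{t-liou}.
\end{proof}

\section{Interior $C^{2,\alpha}$ regularity}\label{S6}
We can now prove the main result.

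\begin{theorem}\label{t-main}
Let $n=2$ and $0<\alpha<\alpha^*(\Lambda/\lambda)$. Let $(F,f)$ be $\alpha$-admissible, and let $u$ be a bounded viscosity solution of \eqref{eq}. Then $u\in C^{2,\alpha}(0)$. More precisely, \eqref{concl} holds for some $P\in\mathcal P_2$ and a controlled constant $C$.
\end{theorem}

\begin{remark}
Concave operators are covered by passing to $-u$. Suppose that $\mu=0$, $\omega_0(L,s)=s$, and the right side of \eqref{osc} is $|x|^\alpha(K_1(|M|+|p|+|s|)+\gamma)$. Dividing $u$ by $\|u\|_{L^\infty}+\|f\|_{C^{0,\alpha}(0)}+\gamma$ shows that $C$ is then linear in this quantity, as in the second part of \cite[Theorem 5.1]{LWZ}.
\end{remark}

We follow the compactness and iteration scheme of \cite{Ca,LWZ}, with Theorem \ref{t-model} in place of the Evans--Krylov theorem.

\begin{lemma}\label{l-key}
Let $n=2$ and $0<\alpha<\alpha^*(K)$. There are $\delta,\eta\in(0,1/2)$, depending only on $\lambda,\Lambda,\alpha$, with the following property. Let $G$ be a model operator with $G(0)=0$, and suppose that
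\[
|v|\le1,\qquad|G(D^2v)|\le\delta\,(1+|D^2v|+|Dv|^2)\quad\text{in }B_1 .
\]
Then $\|v-Q\|_{L^\infty(B_\eta)}\le\eta^{2+\alpha}$ for some $Q\in\mathcal P_2$ with $G(D^2Q)=0$.
\end{lemma}
\begin{proof}
Fix $\alpha'\in(\alpha,\alpha^*(K))$. Let $C_0$ be the constant of Theorem \ref{t-model} for $\alpha'$, and choose $\eta$ with $C_0\eta^{\alpha'-\alpha}\le1/2$. Suppose that the conclusion fails for $G_m$, $v_m$ and $\delta_m\to0$.

For large $m$, the term $\delta_m|D^2v_m|$ can be absorbed into the Pucci operators with constants $\lambda/2$ and $2\Lambda$. Bounded functions satisfying both Pucci inequalities, with a bounded right side and a quadratic gradient term, obey a uniform interior H\"older estimate \cite[Theorem 2]{Sir}. So, along a subsequence, $v_m\to v$ and $G_m\to G$ locally uniformly, and $G(D^2v)=0$.

The Taylor polynomial $Q$ of $v$ at $0$ satisfies $G(D^2Q)=0$ and $|v-Q|\le\eta^{2+\alpha}/2$ in $B_\eta$. By ellipticity, there are $t_m\to0$ with $G_m(D^2Q+t_mI)=0$. For large $m$, the polynomial $Q+t_m|x|^2/2$ satisfies the conclusion for $v_m$, a contradiction.
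\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
The pair $(F,f)$ is also $\epsilon$-admissible for $\epsilon=\min\{\alpha,\bar\alpha/2\}$. Lemma \ref{l-LWZ} gives $P$ satisfying \eqref{concl} with $\epsilon$ in place of $\alpha$. Define the model operator
\[
G_0(M)=G(D^2P+M,DP(0),P(0))-f(0).
\]
Let $s=u(x)$ or $s=P(x)$, so that $|s-P(0)|\le C|x|$. Use \eqref{SC} and \eqref{om} to freeze the gradient and the value at $DP(0)$ and $P(0)$, and then apply \eqref{osc}. This gives
\begin{equation}\label{freeze}
|F(D^2P+M,DP(x)+p,s,x)-f(x)-G_0(M)|\le C\big(|x|^\alpha(1+|M|)+|p|+|p|^2\big).
\end{equation}
Take $M=0$, $p=0$ and $s=P(x)$, and let $x\to0$. We find that $G_0(0)=0$. Then \eqref{freeze} gives the last inequality of \eqref{concl} with exponent $\alpha$.

Let $v(y)=\rho^{-2}(u-P)(\rho y)$, where $\rho$ is a small controlled constant. Then $|v(y)|\le|y|^{2+\epsilon}$ in $B_1$, and by \eqref{freeze},
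\begin{equation}\label{veq}
|G_0(D^2v)|\le C\rho^\alpha\big(|y|^\alpha(1+|D^2v|)+|Dv|+|Dv|^2\big).
\end{equation}
We construct $Q_m\in\mathcal P_2$, starting from $Q_0=0$, such that
\[
G_0(D^2Q_m)=0,\qquad\|v-Q_m\|_{L^\infty(B_{\eta^m})}\le\eta^{m(2+\alpha)} .
\]
Suppose that $Q_m$ is given, and let $r=\eta^m$. In $B_r$ we have $|Q_m|\le2r^2$. Hence $|DQ_m|\le Cr$ and $|D^2Q_m|\le C$ there, with an absolute constant $C$. Put
\[
\tilde v(y)=r^{-2-\alpha}(v-Q_m)(ry),\qquad\tilde G(M)=r^{-\alpha}G_0(D^2Q_m+r^\alpha M).
\]
By \eqref{veq}, $|\tilde G(D^2\tilde v)|\le C\rho^\alpha(1+|D^2\tilde v|+|D\tilde v|^2)$, where $C$ does not depend on $m$. Choose $\rho$ so that $C\rho^\alpha\le\delta$. Lemma \ref{l-key} yields a polynomial $\tilde Q$, and we set $Q_{m+1}=Q_m+r^{2+\alpha}\tilde Q(\cdot/r)$.

Since $|Q_{m+1}-Q_m|\le2\eta^{m(2+\alpha)}$ in $B_{\eta^{m+1}}$, the polynomials $Q_m$ converge to some $Q$ with $|v-Q|\le C|y|^{2+\alpha}$. As $v=o(|y|^2)$, we have $Q=0$. This proves $|u-P|\le C|x|^{2+\alpha}$ in $B_\rho$. In $B_1\setminus B_\rho$ the bound is immediate.
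\end{proof}

\section{Optimality of the exponent}\label{S7}

\begin{theorem}\label{t-sharp}
Let $n\ge2$, $K=\Lambda/\lambda>1$ and $\alpha=\alpha^*(K)$. There is a positively homogeneous model operator $G$ on $\mathcal S^n$ with the following properties.
\begin{enumerate}
\item[(i)] The equation $G(D^2u)=0$ has a nonzero solution $u_*\in C^2(\R^n)$ that is homogeneous of degree $2+\alpha$.
\item[(ii)] There is $u\in C^2(\bar B_1)$ such that $G(D^2u)\in C^{0,\alpha}(0)$ but $u\notin C^{2,\alpha}(0)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The example in (i) is the construction of Fern\'andez-Real \cite{FR}, who treated $K=3$, carried out for a general ratio. Applying (i) to all ratios in $(1,K]$ and using Theorem \ref{t-liou}, we obtain the complete list of subcubic homogeneities. The degrees in $(2,3)$ of homogeneous solutions of planar model equations form exactly the interval $[2+\alpha^*(K),3)$.
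\end{remark}

\begin{proof}[Proof of Theorem \ref{t-sharp}]
It suffices to treat $n=2$. For $n\ge3$ we add $\lambda\sum_{i\ge3}M_{ii}$ to the operator and keep the functions independent of the new variables. Decreasing $\Lambda$ if necessary, we may assume $K\le K_*$, so that $\alpha=\alpha_\triangle(K)$. Put $v_j=ke^{2\pi ij/3}$ and
\[
G(M)=\frac{\lambda}{1-k}\max_{j=0,1,2}\tr(A_{v_j}M).
\]
This model operator is invariant under rotation by $2\pi/3$. Let $t$ and $\psi$ be as in Lemma \ref{l-fun}. In the sector $|\arg x|\le\pi/3$ define
\[
u_*=\re\zeta^{2+\alpha},\qquad\zeta=x_1+i\sqrt K\,x_2 .
\]
There $|\arg\zeta|\le\psi$ and $\tr(A_{v_0}D^2u_*)=0$.

By \eqref{alpha}, $(1+\alpha)\psi=\pi-\arctan\sqrt{3/K}$. So on the ray $\arg x=\pi/3$ we have $\partial_2u_*/\partial_1u_*=-\sqrt K\tan((1+\alpha)\psi)=\sqrt3$, which means that the angular derivative vanishes. Since $u_*$ is even in $x_2$, its extension by rotations through $2\pi/3$ belongs to $C^2(\R^2)$.

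In the sector, $D^2u_*=E(w)+mI$, where $w$ is a positive multiple of $(1+K)\re\zeta^\alpha+2i\sqrt K\im\zeta^\alpha$. By \eqref{sig}, $|\arg\zeta^\alpha|\le\pi/2-t$. Also $2\sqrt K/(1+K)=\sqrt3\tan t$. Hence $|\arg w|\le\pi/3$, so the maximum defining $G$ is attained at $j=0$. This proves (i).

For (ii), let $u=u_*\log(2/|x|)$. Then $D^2u=\log(2/|x|)\,D^2u_*+O(|x|^\alpha)$. Since $G$ is Lipschitz and positively homogeneous, $G(D^2u)=O(|x|^\alpha)$. The Taylor polynomial of $u$ at $0$ is zero, and $u/|x|^{2+\alpha}$ is unbounded.
\end{proof}

\begin{remark}
There is no analogue of the bound $0.88$ for the boundary $C^{2,\alpha}$ regularity of \cite[Theorem 8.1]{LWZ}, even for convex operators in the plane. Let $\psi\in(\pi/2,\pi)$ satisfy $\cos\psi=-k$, and define, for $x_2\ge0$,
\[
u=\im\big(|x_1|+e^{i\psi}x_2\big)^{1+\pi/\psi}.
\]
Then $u=0$ on $\{x_2=0\}$. Also $u_1=0$ on $\{x_1=0\}$, so $u\in C^2$. For $x_1>0$ we have $\Delta u+2ku_{12}=0$ and $u_{12}\ge0$. By symmetry, $u$ solves the convex equation $\Delta u+2k|u_{12}|=0$, whose ellipticity ratio is $K$. The Hessian of $u$ is homogeneous of degree $\pi/\psi-1$, which tends to $0$ as $K\to\infty$.
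\end{remark}

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
\bibitem{BK} A. Baernstein II and L. V. Kovalev, On H\"older regularity for elliptic equations of non-divergence type in the plane, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 295--317.
\bibitem{Be} A. F. Beardon, \emph{The Geometry of Discrete Groups}, Springer, 1983.
\bibitem{BE} H. Br\'ezis and L. C. Evans, A variational inequality approach to the Bellman--Dirichlet equation for two elliptic operators, Arch. Rational Mech. Anal. 71 (1979), 1--13.
\bibitem{Ca} L. A. Caffarelli, Interior a priori estimates for solutions of fully nonlinear equations, Ann. of Math. 130 (1989), 189--213.
\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, American Mathematical Society, 1995.
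\bibitem{CCKS} L. Caffarelli, M. G. Crandall, M. Kocan and A. \'Swiech, On viscosity solutions of fully nonlinear equations with measurable ingredients, Comm. Pure Appl. Math. 49 (1996), 365--397.
\bibitem{CDS} L. Caffarelli, D. De Silva and O. Savin, Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D, Arch. Ration. Mech. Anal. 228 (2018), 477--493.
\bibitem{Ev} L. C. Evans, Classical solutions of fully nonlinear, convex, second-order elliptic equations, Comm. Pure Appl. Math. 35 (1982), 333--363.
\bibitem{FR} X. Fern\'andez-Real, Bellman equations with sub-Lipschitz Hessians, arXiv:2607.11618.
\bibitem{Go} A. Goffi, On the smoothness of solutions of fully nonlinear second order equations in the plane, arXiv:2512.00951.
\bibitem{HZ} Z. Hou and J.-F. Zhu, Improved H\"older regularity for elliptic equations of non-divergence type in the plane, arXiv:2604.11536.
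\bibitem{Hu} Q. Huang, On the regularity of solutions to fully nonlinear elliptic equations via the Liouville property, Proc. Amer. Math. Soc. 130 (2002), 1955--1959.
\bibitem{IM} T. Iwaniec and J. J. Manfredi, Regularity of $p$-harmonic functions on the plane, Rev. Mat. Iberoamericana 5 (1989), 1--19.
\bibitem{Kr} N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 487--523.
\bibitem{LWZ} Y. Lian, L. Wang and K. Zhang, Pointwise regularity for fully nonlinear elliptic equations in general forms, arXiv:2012.00324.
\bibitem{LZ} Y. Lian and K. Zhang, Pointwise regularity for locally uniformly elliptic equations and applications, arXiv:2405.07199.
\bibitem{Ni} L. Nirenberg, On nonlinear elliptic partial differential equations and H\"older continuity, Comm. Pure Appl. Math. 6 (1953), 103--156.
\bibitem{Sim} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997), 391--407.
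\bibitem{Sir} B. Sirakov, Solvability of uniformly elliptic fully nonlinear PDE, Arch. Ration. Mech. Anal. 195 (2010), 579--607.
\end{thebibliography}
\end{document}
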